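\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{A Square Root Suffices:\\ The Nonscalar Cost of Evaluating a Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a polynomial of degree $n$ is evaluated at a matrix or a ciphertext, most of the cost comes from nonscalar multiplications. Paterson and Stockmeyer showed in 1973 that about $\sqrt n$ of these are necessary and that about $\sqrt{2n}$ are sufficient. This paper closes the gap: $\sqrt n+O(\sqrt n/\log n)$ multiplications suffice over every commutative ring. The constants of the evaluation scheme solve a non-convex coefficient-matching problem. The scheme is designed so that the Jacobian of this problem satisfies a global rank condition, and Gauss-Newton finds the constants from any starting value. Read in the opposite direction, the rank condition shows that the error term has the right order. Over a field of characteristic zero, the worst-case cost is $\sqrt n+\Theta(\sqrt n/\log n)$.
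\end{abstract}

\section{Introduction}

Polynomials are routinely evaluated at large matrices \citep{higham2008} and at encrypted numbers \citep{chen2019}. In both settings, multiplying two intermediate results is far more expensive than taking a linear combination. The relevant cost is then the number of these \textit{nonscalar} multiplications. \citet{ps1973} showed that, after preprocessing the coefficients, $\sqrt{2n}+O(\log n)$ of them are enough for any polynomial of degree $n$. They also showed, by counting parameters, that $\sqrt n-O(1)$ are needed. Better schemes have since been found for small degrees. To our knowledge, the factor $\sqrt2$ between the two bounds has remained open.

This paper shows that \textit{the parameter count gives the right constant}, and it determines the order of the next term. The upper bound is related to an idea that \citet{fz2023} developed for moment estimation. A non-convex least-squares problem can be solved globally when the Jacobian of the moments, and its averages along segments, satisfy a rank condition. Here the moments are the coefficients of the polynomial that a scheme outputs, and the unknowns are the constants of the scheme. Unlike an econometric model, the scheme can be chosen. The one chosen here is short, and the rank condition holds for it everywhere.

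The factor $\sqrt2$ has a simple origin. Paterson and Stockmeyer spend $b$ multiplications on the powers $x^2,\dots,x^b$, which carry no information about the target. Each remaining multiplication combines these powers in both of its factors, and so carries about $2b$ coefficients. With $m$ multiplications, this reaches degree $2b(m-b)\le m^2/2$. To reach $m^2$, almost every product has to play both roles: carry coefficients of its own, and serve as a building block for later products. The building blocks then depend on the unknowns, which makes the system highly non-linear. The construction below keeps them monic, with degrees in prescribed residue classes. The Jacobian is then triangular with unit diagonal, whatever values the unknowns take.

Reusing products has a price, since degrees double each time it is done. Only $O(\log n)$ doublings fit below degree $n$, and a fraction of order $1/\log n$ of the parameters is lost. One could hope to avoid this loss by letting the degrees grow far beyond $n$ and cancelling the excess at the end. The second main result shows that no such scheme exists in characteristic zero. If a short scheme could produce every polynomial, the column space of its Jacobian would contain all polynomials of degree $n$ and little else. It would also contain the product of two large spaces of polynomials, and a degeneration argument shows that the two properties are incompatible.

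\paragraph{Structure of the paper.} Section \ref{sec:main} states the rank condition and the two theorems. Section \ref{sec:lit} discusses earlier work and explains how the rank condition leads to a lower bound. Section \ref{sec:build} describes the scheme, and Section \ref{sec:ex} works through a small example. Appendices \ref{apx:upper} and \ref{apx:lower} contain the proofs.

\paragraph{Notation:} Logarithms are in base 2, and $\Pol_n$ is the set of polynomials in $x$ of degree at most $n$. Intervals such as $[a,b)$ contain integers only. For spaces of polynomials $U,E$, the product $U\cdot E$ is the span of all $ue$ with $u\in U$, $e\in E$. The projective space of $E$ is $\PP(E)$, and $[A]$ is the line through $A\ne0$.

\section{Polynomial Evaluation at the Parameter Count}\label{sec:main}

Let $R$ be a non-zero commutative ring. A \textit{scheme} with $m$ steps starts from $p_{-1}=1$, $p_0=x$ and computes:
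\begin{equation}\label{eq:scheme}
p_j=A_jB_j,\qquad A_j,B_j\in E_{j-1}:=\operatorname{span}_R(p_{-1},\dots,p_{j-1}),\qquad j=1,\dots,m.
\end{equation}
Its output is an element of $E_m$. The coefficients of the linear combinations are the \textit{constants} of the scheme, and they may depend on the target in any way. This is the usual division-free nonscalar model \citep{bcs1997}. Write $C_R(n)$ for the least $m$ such that every $f\in\Pol_n$ is the output of a scheme with at most $m$ steps.

A scheme with $m$ steps has
\[ D(m)=\sum_{j=1}^m 2(j+1)+m+2=m^2+4m+2 \]
constants. Producing all of $\Pol_n$ requires $D(m)\ge n+1$. This follows by counting over a finite field, by comparing dimensions over an infinite field, and by reduction modulo a maximal ideal in general. Hence $C_R(n)\ge\sqrt n-2$. Table \ref{tab:bounds} compares the classical bounds with those proved here.

\begin{table}[h]\centering
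\caption{Nonscalar multiplications for polynomials of degree $n$}\label{tab:bounds}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}\hline\hline
 & Lower bound & Upper bound\\ \hline
\citet{ps1973} & $\sqrt n-O(1)$ & $\sqrt{2n}+O(\log n)$\\
Theorems \ref{th:upper} and \ref{th:lower} & $\sqrt n+\Omega(\sqrt n/\log n)$ & $\sqrt n+O(\sqrt n/\log n)$\\ \hline\hline
\end{tabular}
\end{table}

\subsection{Main Assumption}

Consider a family of schemes whose constants are integer polynomials in a vector $\theta$ of $N$ parameters, and whose outputs have degree less than $N$. Let $g(\theta)$ collect the $N$ coefficients of the output, and let $G(\theta)=\partial_\theta g(\theta)$. Evaluating a target with coefficient vector $c$ amounts to solving $g(\theta)=c$. Over the reals, this means minimizing
\[ Q(\theta)=\tfrac12\,[g(\theta)-c]'W[g(\theta)-c] \]
for a positive definite weighting matrix $W$. The Gauss-Newton iteration with unit step is:
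\begin{equation}\label{eq:gn}
\theta^{(t+1)}=\theta^{(t)}-[G'WG]^{-1}G'W[g(\theta^{(t)})-c],\qquad G=G(\theta^{(t)}).
\end{equation}

\begin{assumption}\label{ass:rank}
The parameters and the coefficients can be ordered so that $g_i(\theta)=\theta_i+h_i(\theta_1,\dots,\theta_{i-1})$ for $i=1,\dots,N$, where each $h_i$ is a polynomial with integer coefficients.
\end{assumption}

Assumption \ref{ass:rank} is a global rank condition. It makes $G(\theta)$ lower triangular with unit diagonal, a property that is preserved by averaging. It places no restriction on the curvature of $Q$.

\begin{lemma}\label{lem:gn}
Suppose Assumption \ref{ass:rank} holds. 1) Over any commutative ring, $g(\theta)=c$ has a unique solution $\theta^\dagger$, whose entries are integer polynomials in $c$. 2) Over the reals, let $\overline G(\theta)=\int_0^1G(\omega\theta+(1-\omega)\theta^\dagger)d\omega$. Then $G(\theta)'W\overline G(\theta)$ is non-singular for all $\theta$, and $\theta^\dagger$ is the only stationary point of $Q$. 3) From any starting value, (\ref{eq:gn}) reaches $\theta^\dagger$ in at most $N$ iterations.
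\end{lemma}

\subsection{Upper and Lower Bounds}

The first theorem says that Assumption \ref{ass:rank} can be met with almost no waste.

\begin{theorem}[Upper Bound]\label{th:upper}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$, some family of schemes satisfies Assumption \ref{ass:rank} with $n<N\le2n$ and has at most $\sqrt n+11\sqrt n/\log n$ steps. Consequently, for every commutative ring $R$:
\[ C_R(n)\le\sqrt n+11\,\frac{\sqrt n}{\log n}. \]
\end{theorem}

Together with the parameter count, Theorem \ref{th:upper} gives $C_R(n)/\sqrt n\to1$ for every non-zero $R$. The bound covers all polynomials, and not only generic ones. By Lemma \ref{lem:gn}, the preprocessing uses neither divisions nor roots. A polynomial with integer coefficients is therefore evaluated with integer constants.

\begin{theorem}[Lower Bound]\label{th:lower}
There is an absolute constant $n_1$ such that, for all $n\ge n_1$ and every field $K$ of characteristic zero:
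\[ C_K(n)\ge\sqrt n+10^{-6}\,\frac{\sqrt n}{\log n}. \]
\end{theorem}

Theorem \ref{th:lower} does not restrict the degrees of the intermediate results, the depth of the scheme, or the way the constants are obtained. It concerns exact evaluation, and says nothing about polynomials that are only limits of outputs. Inverting the two bounds gives the following.

\begin{corollary}\label{cor:deg}
Over a field of characteristic zero, the largest $n$ such that every polynomial in $\Pol_n$ can be evaluated with $m$ nonscalar multiplications is $m^2-\Theta(m^2/\log m)$.
\end{corollary}

\section{Assumption \ref{ass:rank} and its relation to the literature}\label{sec:lit}

\paragraph{Preprocessing and numerical search.} Products of two monic factors, each carrying free lower-order terms, are the basic device of \citet{rw1972} and \citet{ps1973}. They are used here as well. The goal of making the gates that build a basis also carry information has a precedent in the work of \citet{nech1962} on the number of conjunctions in Boolean circuits. The difficulty for polynomials is that degrees grow and the excess must not reach the output.

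For matrix polynomials, \citet{sastre2018} reuses earlier products and obtains the constants by solving non-linear equations. \citet{jfr2023} fit the constants of general schemes by Gauss-Newton, without a guarantee of global convergence. \citet{jl2025} show that the set of outputs with $m$ multiplications has dimension $m^2$. For small $m$, they study the largest degree for which all polynomials belong to this set or to its closure. Corollary \ref{cor:deg} gives the asymptotic answer for the set itself. In particular, the deficit relative to the dimension is much larger than $O(m)$.

\paragraph{Rank conditions.} The matrix $G(\theta)'W\overline G(\theta)$ in Lemma \ref{lem:gn} is the one introduced by \citet{fz2023}, who use it to exclude local optima. They assume uniform bounds on its singular values and obtain geometric convergence for small steps. Those bounds need not hold here. Triangularity takes their place and gives termination in finitely many steps.

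\paragraph{Necessity of a rank condition.} Any collection of schemes that covers $\Pol_n$ satisfies a weak form of the rank condition. Call a scheme \textit{reduced} if $p_{-1},\dots,p_m$ are linearly independent. Let $\T$ be the span of the partial derivatives of its output with respect to all $D(m)$ constants.

\begin{proposition}[Necessity]\label{prop:nec}
Let $K$ be a field of characteristic zero and $n\ge2$. There are an integer $m\le C_K(n)$ and an irreducible variety $Z$ of reduced schemes with $m$ steps, over the algebraic closure of $K$, such that $\dim Z\ge n+1$ and the following holds. Set $\delta=D(m)-n-1$ and $H=\lfloor m/2\rfloor$. Every scheme in $Z$ has a space of polynomials $U$ with:
\[ \Pol_n\subseteq\T,\qquad U\cdot E_H\subseteq\T,\qquad \dim U\ge m-2\delta/m. \]
Moreover, $U$ and $\T$ have constant dimension and depend algebraically on the scheme.
\end{proposition}

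The number $\delta$ measures the slack in the parameter count. When it is small, the constants can be chosen almost freely within $Z$. At the same time, $\T$ exceeds $\Pol_n$ by at most $\delta$ dimensions. The next result shows that these two consequences conflict.

\begin{proposition}[Slack]\label{prop:slack}
In Proposition \ref{prop:nec}, $\delta>10^{-5}m^2/\log m$ whenever $m$ exceeds an absolute constant.
\end{proposition}

The proof uses the freedom in $Z$ to pass to a limit in which $E_H$ contains many polynomials that vanish to high order at one point. It arranges for these orders to have few repeated differences. Orders add under multiplication, so $U\cdot E_H$ must then have many orders above $n$, which $\T$ cannot accommodate. Following orders of vanishing through a degeneration is familiar from limit linear series \citep{eh1986}. Bounding a product of spaces by a sumset of orders is also standard, see \citet{bcz2018}.

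\section{Construction of the Scheme}\label{sec:build}

\subsection{Stages, generations and windows}

The scheme has three tuning parameters: a number of stages $S$, a block length $l$, and a group size $k$. Set:
\[ \Lambda=\operatorname{lcm}(1,\dots,S),\qquad w=\Lambda l,\qquad T_s=3^skw,\qquad T=T_S. \]
It is assumed throughout that $k\Lambda$ divides $l$ and that $3T\le2l^2$. The building blocks come in generations of $l$ polynomials. The first two are the monomials $q_{0,j}=x^j$ and $q_{1,j}=x^{l+j}$, for $j\in[0,l)$. Stage $s=1,\dots,S$ produces generation $s+1$ from the basis $\B_s=\{q_{r,i}:r\in[0,s),\ i\in[0,l)\}$. It proceeds as follows.

\paragraph{1. Exponents.} Write each $j\in[0,l)$ uniquely as $j=j_0+k(j_1+j_2\Lambda/s)$, with $j_0\in[0,k)$, $j_1\in[0,\Lambda/s)$ and $j_2\in[0,ls/(k\Lambda))$. Set:
\[ \alpha_j=T_s+l+j_0w,\qquad \beta_j=\alpha_j+kw,\qquad o_j=j_1sl+2j_2kw. \]

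\paragraph{2. Products.} For linear combinations $a_j,b_j$ of the elements of $\B_s$, compute:
\begin{equation}\label{eq:gate}
q_{s+1,j}=(x^{\alpha_j}+q_{s,j}+a_j)(x^{\beta_j}+b_j)-x^{\alpha_j+\beta_j},\qquad Y_s=\sum_{j=0}^{l-1}x^{o_j}q_{s+1,j}.
\end{equation}

\paragraph{3. Parameters.} Give the coefficient of $e\in\B_s$ in $a_j$ the \textit{index} $o_j+\beta_j+\deg e$. Give the coefficient of $e$ in $b_j$ the index $o_j+\alpha_j+\deg e$. Each $t$ in the \textit{core} $I_s=[3T,2sl^2)$ is the index of exactly one coefficient (Lemma \ref{lem:tile}). That coefficient is the parameter $\theta_{s,t}$. All other coefficients are set to zero.

\paragraph{4. Margins.} Let $n_s=2sl^2+3T$. Introduce one more parameter $\theta_{s,t}$ for each $t\in[0,n_s)\setminus I_s$, and set:
\[ F_s=Y_s+\sum_{t\in[0,n_s)\setminus I_s}\theta_{s,t}x^t. \]

The output is $F=\sum_{s=1}^Sx^{O_s}F_s$, where $O_s=n_1+\dots+n_{s-1}$. Each stage thus fills its own window of $n_s$ coefficients. The term $q_{s,j}$ in (\ref{eq:gate}) fixes the degree of the new building block, independently of $\theta$. The terms $a_j,b_j$ carry the information, and the margins absorb what spills over the ends of the core.

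\begin{proposition}\label{prop:scheme}
This family satisfies Assumption \ref{ass:rank} with $N=S(S+1)l^2+3ST$. Its number of steps is at most:
\begin{equation}\label{eq:cost}
(S+2)l+\frac{6ST}{l}+S(2\log N+1)\Big(\frac lk+3k+2\Big).
\end{equation}
\end{proposition}

\subsection{Choice of the tuning parameters}

The first term of (\ref{eq:cost}) is about $(1+3/(2S))\sqrt N$, so $S$ should be large. The margins grow exponentially with $S$, which limits it to a multiple of $\log n$. Theorem \ref{th:upper} takes $S=\lfloor(\log n)/7\rfloor$ and $k=\lceil n^{1/50}\rceil$, and lets $l$ be the smallest multiple of $k\Lambda$ with $S(S+1)l^2>n$. These choices are asymptotic. They are not meant to compete with the schemes known for small degrees, and no claim is made about floating-point stability.

\section{A pen and pencil example}\label{sec:ex}

A product of the form (\ref{eq:gate}), with small exponents, already shows the mechanism:
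\[ q=(x^3+x+a)(x^4+b)-x^7=x^5+ax^4+bx^3+bx+ab. \]
Add a margin parameter $c$. The coefficients of $x^4$, $x^3$ and $1$ in $q+c$ are $g(a,b,c)=(a,b,ab+c)$, which has the form in Assumption \ref{ass:rank}. Take $W=I$ and the target $(1,1,0)$. At $(0,0,c)$, the Hessian of $Q$ has eigenvalues $1$ and $1\pm c$, so $Q$ is not convex. Started at the origin, Gauss-Newton moves to $(1,1,0)$ and then to the solution $(1,1,-1)$.

The polynomial $q$ is monic of degree 5 for all $a,b$, so it can be reused. Consider $(x^6+A)(x^9+B)$ with $A,B\in\operatorname{span}(1,x,q)$. Its derivatives in the six new parameters are monic, of degrees $9,10,14$ and $6,7,11$. This one multiplication controls six coefficients, compared with four if $q$ were not reused. The six degrees are distinct modulo 6. Copies of the product, shifted by multiples of 6, therefore cover a long range of coefficients without gaps or overlaps.

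\section{Conclusion}

The nonscalar cost of evaluating polynomials of degree $n$ is asymptotic to $\sqrt n$. In characteristic zero, the excess over $\sqrt n$ is of order $\sqrt n/\log n$. Both results come from the Jacobian of the coefficient map. The upper bound arranges for it to have full rank everywhere, and the lower bound uses the fact that it must have full rank somewhere. The constant in the second term, and the order of that term in positive characteristic, are left open.

\appendix

\section{Proofs for the Upper Bound}\label{apx:upper}

\paragraph{Proof of Lemma \ref{lem:gn}.} 1) Set $\theta_i^\dagger=c_i-h_i(\theta_1^\dagger,\dots,\theta^\dagger_{i-1})$ successively.

2) Both $G(\theta)$ and $\overline G(\theta)$ are lower triangular with unit diagonal, so $\det[G(\theta)'W\overline G(\theta)]=\det W>0$. Integrating along the segment gives $g(\theta)-c=\overline G(\theta)(\theta-\theta^\dagger)$. The gradient of $Q$ is thus $G(\theta)'W\overline G(\theta)(\theta-\theta^\dagger)$, which vanishes only at $\theta^\dagger$.

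3) Since $G$ is invertible, the step in (\ref{eq:gn}) is $G^{-1}[g(\theta)-c]$. Suppose $\theta$ agrees with $\theta^\dagger$ in its first $i$ entries. The first $i$ entries of $g(\theta)-c$ are then zero, and the next one is $\theta_{i+1}-\theta^\dagger_{i+1}$. Multiplying by $G^{-1}$, which is lower triangular with unit diagonal, leaves these $i+1$ entries unchanged. The next iterate agrees with $\theta^\dagger$ in its first $i+1$ entries. \qed

\medskip
In the rest of this appendix, polynomials are elements of $\mathbb Z[\theta][x]$, and degrees are taken in $x$.

\begin{lemma}[Degrees]\label{lem:deg}
For $s=1,\dots,S+1$: (i) every $q_{r,j}$ with $r\le s$ is monic, with $\deg q_{r,j}\le T_s$ and $\deg q_{r,j}\equiv rl+j\pmod w$; (ii) every $q_{s,j}$ has larger degree than every element of $\B_s$. In addition, $\deg q_{s+1,j}=\beta_j+\deg q_{s,j}$ for $s\le S$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:deg}.} For $s=1$, both claims follow from $2l\le T_1$. Suppose they hold for some $s\le S$. Expanding (\ref{eq:gate}) gives:
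\[ q_{s+1,j}=x^{\beta_j}(q_{s,j}+a_j)+(x^{\alpha_j}+q_{s,j}+a_j)\,b_j. \]
Both $a_j$ and $b_j$ have smaller degree than $q_{s,j}$, and $\deg q_{s,j}\le T_s<\alpha_j<\beta_j$. The first term is therefore monic of degree $\beta_j+\deg q_{s,j}$, and the second has smaller degree. Since $\beta_j\equiv l\pmod w$, the new degree is congruent to $(s+1)l+j$. It exceeds $T_s$, which gives (ii). Finally, $\beta_j\le T_s+2kw\le2T_s$, so the new degree is at most $3T_s=T_{s+1}$. \qed

\begin{lemma}[Tiling]\label{lem:tile}
In stage $s$, each $t\in I_s$ is the index of exactly one coefficient. Also, $\deg Y_s<n_s$.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:tile}.} Since $w=sl\cdot\Lambda/s$:
\begin{align*}
o_j+\alpha_j&=T_s+l+sl\,\big[j_1+(j_0+2kj_2)\Lambda/s\big],\\
o_j+\beta_j&=T_s+l+sl\,\big[j_1+(j_0+k+2kj_2)\Lambda/s\big].
\end{align*}
As $j$ varies, the two brackets together take each value in $[0,2l)$ exactly once. The indices are thus the numbers $T_s+l+sl\nu+\deg e$, with $\nu\in[0,2l)$ and $e\in\B_s$.

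By Lemma \ref{lem:deg}, and because $sl$ divides $w$, the degrees of $\B_s$ form a complete residue system modulo $sl$ and lie in $[0,T_s]$. Given $t\in I_s$, exactly one $e\in\B_s$ makes $t-T_s-l-\deg e$ a multiple of $sl$. This number is at least $3T-2T_s-l\ge0$ and less than $2sl^2$. It therefore equals $sl\nu$ for exactly one $\nu\in[0,2l)$.

For the last claim, $o_j+\beta_j+\deg q_{s,j}<T_s+l+2sl^2+T_s\le n_s$. \qed

\paragraph{Proof of Proposition \ref{prop:scheme}.} \textbf{Rank condition.} By Lemma \ref{lem:tile}, $\deg F_s<n_s$. Hence the coefficient of $x^{O_s+t}$ in $F$ is the coefficient of $x^t$ in $F_s$, for $t\in[0,n_s)$. Pair it with $\theta_{s,t}$. There are $\sum_sn_s=N$ such pairs. List the cores first, by increasing $s$ and, within each core, by decreasing $t$. List the margins last.

The polynomials $q_{s,j}$ and the basis $\B_s$ involve only core parameters of earlier stages. As a function of a single core parameter $\theta_{s,t}$, the polynomial $Y_s$ is affine. Its slope is
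\[ x^{o_j}(x^{\beta_j}+b_j)\,e\qquad\text{or}\qquad x^{o_j}(x^{\alpha_j}+q_{s,j}+a_j)\,e, \]
according to whether the parameter is the coefficient of $e$ in $a_j$ or in $b_j$. In both cases the slope is monic of degree $t$.

For $t\in I_s$, it follows that the coefficient of $x^t$ in $Y_s$ has slope 1 in $\theta_{s,t}$. It also follows that this coefficient does not involve the core parameters $\theta_{s,t'}$ with $t'<t$. So it equals $\theta_{s,t}$ plus an integer polynomial in parameters listed earlier. A margin coefficient equals its own parameter plus an integer polynomial in core parameters. This is Assumption \ref{ass:rank}.

\textbf{Cost.} The monomials $x^2,\dots,x^{2l-1}$ take $2l-2$ steps. Each stage then uses:
\begin{itemize}\setlength{\itemsep}{0pt}
\item $l$ steps for the products in (\ref{eq:gate}).
\item $l/k$ steps for $Y_s$. The exponent $o_j$ does not depend on $j_0$, so the $k$ terms that share it are added before multiplying.
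\item $6T/l$ steps for the margins and shifts. The margins are two polynomials of degree less than $3T$, each of which takes $3T/l-1$ steps by Horner's rule in $x^l$. One of them is multiplied by $x^{2sl^2}$, and $F_s$ is multiplied by $x^{O_s}$.
\item At most $l/k+3k+2$ auxiliary monomials. These are $x^{\alpha_j}$, $x^{\beta_j}$ and $x^{\alpha_j+\beta_j}$, which depend only on $j_0$, together with $x^{o_j}$, $x^{2sl^2}$ and $x^{O_s}$.
\end{itemize}
Since $\alpha_j+\beta_j\le4T<N$, every auxiliary monomial has degree less than $N$. Each takes at most $2\log N$ steps by repeated squaring. Adding up gives (\ref{eq:cost}). \qed

\paragraph{Proof of Theorem \ref{th:upper}.} Take $S,k,l$ as in Section \ref{sec:build}. \citet{hanson1972} proves that $\operatorname{lcm}(1,\dots,S)<3^S$. Since $(\log3)/7<0.2265$:
\[ k\Lambda=O(n^{0.247}),\qquad T/l=3^Sk\Lambda=O(n^{0.473}),\qquad l=\sqrt{\frac{n}{S(S+1)}}+O(n^{0.247}). \]
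In particular, $l$ is of order $\sqrt n/\log n$. For large $n$, this gives $3T\le2l^2$ and $n<N=(1+o(1))n$. The first term of (\ref{eq:cost}) is:
\[ (S+2)l=\sqrt n\,\Big(1+\frac3{2S}+O(S^{-2})\Big)=\sqrt n+(10.5+o(1))\frac{\sqrt n}{\log n}. \]
The other terms are $O(n^{0.48}\log n)$. This proves the bound on the number of steps. Lemma \ref{lem:gn} then shows that every polynomial of degree less than $N$ is an output, over any commutative ring. \qed

\section{Proofs for the Lower Bound}\label{apx:lower}

Schemes in this appendix are defined over the algebraic closure $\overline K$ of $K$. Two standard facts are used \citep[Lemma III.10.5 and Exercise II.3.22]{hart1977}. In characteristic zero, a dominant morphism of irreducible varieties has surjective differential on a dense open set. Every non-empty fiber of a dominant morphism of irreducible varieties has dimension at least the difference of their dimensions.

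\subsection{The rank condition}

\paragraph{Proof of Proposition \ref{prop:nec}.} A step with $p_j\in E_{j-1}$ can be deleted. So every polynomial over $K$ of degree at most $n$ is the output of a reduced scheme with at most $C_K(n)$ steps. These polynomials are Zariski dense in $\Pol_n$ over $\overline K$. For each $m$, the reduced schemes with output in $\Pol_n$ form a locally closed subset of $\overline K^{D(m)}$. For some $m\le C_K(n)$, an irreducible component $Z$ of this set must therefore dominate $\Pol_n$. This gives $\dim Z\ge n+1$ and $\delta\ge0$. After replacing $Z$ by a dense open subset, the differential of the output map along $Z$ is onto $\Pol_n$. Hence $\Pol_n\subseteq\T$.

The chain rule, applied backwards as in \citet{bs1983}, gives polynomials $w_j$ with the following property. Adding $\varepsilon\varphi$ to $p_j$, with all later constants held fixed, adds $\varepsilon w_j\varphi+O(\varepsilon^2)$ to the output. Define the multipliers $u_j=w_jB_j$ and $v_j=w_jA_j$. The partial derivatives with respect to the constants in $A_j$ and $B_j$ are $u_jp_i$ and $v_jp_i$, for $-1\le i<j$. Let $U$ be the span of the $u_j,v_j$ with $j>H$. Then $U\cdot E_H\subseteq\T$.

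List these $2(m-H)\ge m$ multipliers by decreasing $j$. Call one redundant if it lies in the span of those listed before it. The $j+1\ge m/2$ partial derivatives attached to a redundant multiplier lie in the span of those attached to earlier ones, because $E_{j-1}$ increases with $j$. They can be discarded without changing $\T$. Since $\dim\T\ge n+1$, at most $\delta$ of the $D(m)$ derivatives can be discarded. So at most $2\delta/m$ multipliers are redundant, and $\dim U\ge m-2\delta/m$.

Both $U$ and $\T$ are spanned by polynomials whose coefficients are polynomials in the constants. Shrinking $Z$ once more makes their dimensions constant, so that they define morphisms to Grassmannians. \qed

\subsection{Limits of schemes}

All the spaces above consist of polynomials of degree at most $2^m$. To a scheme in $Z$, attach the point
\[ \big([A_1],[B_1],E_1,\ \dots,\ [A_H],[B_H],E_H,\ U,\ \T\big) \]
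of a product of Grassmannians. Let $\overline Z$ be the closure of the set of these points, an irreducible projective variety. Let $Z_j$ be its projection onto the first $3j$ coordinates, with $Z_0$ a point. By definition, each point of $Z_j$ extends to a point of $\overline Z$. The following conditions are closed, so they hold on all of $\overline Z$:
\begin{equation}\label{eq:closed}
A_j,B_j\in E_{j-1}\subset E_j,\qquad A_jB_j\in E_j,\qquad \Pol_n\subseteq\T,\qquad U\cdot E_H\subseteq\T.
\end{equation}
The dimensions are the same as on $Z$. In particular, $\dim E_j=j+2$ and $\dim\T\le D(m)$.

\begin{lemma}[Freedom]\label{lem:free}
There are integers $\lambda_1,\dots,\lambda_H\ge0$, with $\sum_j\lambda_j\le\delta$, that have the following property. For every point of $Z_{j-1}$, the pairs $([A_j],[B_j])$ that occur in its extensions to $Z_j$ form a closed subset of $\PP(E_{j-1})\times\PP(E_{j-1})$ of dimension at least $2j-\lambda_j$.
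\end{lemma}

\paragraph{Proof of Lemma \ref{lem:free}.} Let $Z_j'$ be the projection of $\overline Z$ onto the first $3j-1$ coordinates. For an actual scheme, $E_j=E_{j-1}+\overline KA_jB_j$ is determined by the preceding coordinates. Hence $\dim Z_j'=\dim Z_j$. Set $\lambda_j=2j-(\dim Z_j-\dim Z_{j-1})$.

The sets in the statement are the fibers of the surjection $Z_j'\to Z_{j-1}$. They are closed and have dimension at least $2j-\lambda_j$. They lie in a product of two projective spaces of dimension $j$, so $\lambda_j\ge0$.

In a reduced scheme, the lines $[A_j],[B_j]$ for $j\le H$ determine the constants of the first $H$ steps, up to $2H$ scale factors. Therefore:
\[ n+1\le\dim Z\le\dim Z_H+2H+\sum_{j>H}2(j+1)+m+2=D(m)-\sum_{j\le H}\lambda_j. \qquad\qed \]

\medskip
Fix $\xi\in\overline K$. For a finite-dimensional space of polynomials $E$, let $\Delta(E)$ be the set of orders of vanishing at $\xi$ of its non-zero elements. This set has exactly $\dim E$ elements, and $\Delta(\Pol_n)=[0,n]$. A \textit{chain} is a sequence of pairs of integers that is strictly increasing in both coordinates.

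\begin{lemma}[Chains]\label{lem:chain}
Let $\dim E=j+1$, and let $V\subseteq\PP(E)\times\PP(E)$ be closed and non-empty, with $\dim V\ge2j-\lambda$. Say that $(a,b)\in\Delta(E)^2$ is realized if $V$ contains a pair $([A],[B])$ with $\ord_\xi A=a$ and $\ord_\xi B=b$. Then every chain in $\Delta(E)^2$ contains at most $\lambda$ pairs that are not realized.
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:chain}.} Let $d_0<\dots<d_j$ be the elements of $\Delta(E)$. Let $E^{(i)}$ be the subspace of polynomials of order at least $d_i$, with $E^{(j+1)}=0$. Each $E^{(i+1)}$ is a hyperplane in $E^{(i)}$. Let $\widehat V\subseteq E\times E$ be the zero set of the bihomogeneous equations of $V$. It is a closed cone of dimension at least $2j+2-\lambda$. Define:
\[ \widehat V_{i,i'}=\widehat V\cap\big(E^{(i)}\times E^{(i')}\big),\qquad \kappa(i,i')=\dim\big(E^{(i)}\times E^{(i')}\big)-\dim\widehat V_{i,i'}\ \ge0. \]
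Then $\kappa(0,0)\le\lambda$. Intersecting a closed cone with a hyperplane through the origin lowers its dimension by at most one. Hence $\kappa$ is non-increasing in each argument.

If $(d_i,d_{i'})$ is not realized, then $\widehat V_{i,i'}=\widehat V_{i+1,i'}\cup\widehat V_{i,i'+1}$. One of the two sets on the right has the same dimension as $\widehat V_{i,i'}$. It follows that $\kappa(i+1,i'+1)\le\kappa(i,i')-1$. Along a chain, this can happen at most $\lambda$ times. \qed

\subsection{Sets with few repeated differences}

For a finite set of integers $\Gamma$ and $d\ge1$, let $r_\Gamma(d)$ be the number of pairs in $\Gamma$ with difference $d$. The next lemma is an application of the method of conditional expectations.

\begin{lemma}[Selection]\label{lem:select}
Let $L\ge2$. Suppose $\Gamma$ is built in $L$ rounds, starting from the empty set. In each round, one element is added from an offered set of at least $L^2/2$ integers outside $\Gamma$. The offer may depend on the past. The elements can be chosen so that, for every set $X$ of $L$ integers:
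\[ |X+\Gamma|\ge\frac{L^2}{2\log L+8}. \]
\end{lemma}

\paragraph{Proof of Lemma \ref{lem:select}.} Let $\Psi=\sum_{d\ge1}(2^{r_\Gamma(d)}-1)$. Adding $y$ raises each $r_\Gamma(d)$ by some $i\in\{0,1,2\}$, and $2^i-1\le3i/2$. So $\Psi$ increases by at most $\frac32\sum_{\gamma\in\Gamma}2^{r_\Gamma(|y-\gamma|)}$. For fixed $\gamma$, each value of $|y-\gamma|$ arises from at most two $y$. The average of $2^{r_\Gamma(|y-\gamma|)}$ over the offered set is thus at most $1+4\Psi/L^2$. Since $|\Gamma|\le L$, some offered $y$ increases $\Psi$ by at most $(6/L)(\Psi+L^2/4)$. Choose such a $y$ in each round.

At the end, $\Psi+L^2/4\le e^6L^2/4$. This gives $r_\Gamma(d)\le2\log L+7$ for all $d$. The equation $x+\gamma=x'+\gamma'$ has $L^2$ solutions with $x=x'$, and at most $L^2(2\log L+7)$ solutions with $x\ne x'$. By the Cauchy-Schwarz inequality, $|X+\Gamma|$ is at least $L^4$ divided by the total number of solutions. \qed

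\subsection{Proofs of Proposition \ref{prop:slack} and Theorem \ref{th:lower}}

\paragraph{Proof of Proposition \ref{prop:slack}.} Suppose $m$ is large and $\delta\le10^{-5}m^2/\log m$. Set:
\[ L=\lfloor m/100\rfloor,\qquad \lambda=\lfloor8\delta/m\rfloor+1. \]
For large $m$, $\lambda\le L/8$. Call step $j$ \textit{good} if $\lambda_j\le\lambda$. By Lemma \ref{lem:free}, at most $m/8$ steps are not good. So at least $m/3$ of the steps $L<j\le H$ are good.

A point of $\overline Z$ is now built one step at a time. Start from any point of $Z_L$. In characteristic zero, the Wronskian of a basis of $E_L$ is a non-zero polynomial. Choose $\xi$ where it does not vanish, so that $\Delta(E_L)=[0,L+1]$.

Write $\Delta$ for the current set of orders, which can only grow. At steps that are not good, extend the point arbitrarily. At a good step, Lemmas \ref{lem:free} and \ref{lem:chain} show that all but $\lambda$ pairs of any chain in $\Delta^2$ are realized. If $(a,b)$ is realized, then by (\ref{eq:closed}) the point can be extended so that $a+b\in\Delta$. Applying this repeatedly to the pairs whose sums are still missing gives the following rule.
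\begin{quote}
$(\ast)$ Given a chain of $c$ pairs in $\Delta^2$, at most $c$ good steps are enough to put all but $\lambda$ of its sums into $\Delta$.
\end{quote}

Call $a_1<\dots<a_r$ in $\Delta$ an $(r,\sigma)$-set if consecutive elements differ by at least $\sigma$. Rule $(\ast)$ gives two operations on such a set.
\begin{itemize}\setlength{\itemsep}{0pt}
\item \textit{Stretching.} The chain $(a_i,a_i)$ yields an $(r-\lambda,2\sigma)$-set, using at most $r$ good steps.
\item \textit{Filling.} The sums of the two chains $(a_i,a_i)$ and $(a_i,a_{i+1})$ interlace, with gaps at least $\sigma$. They yield a $(2r-1-2\lambda,\sigma)$-set, using at most $2r-1$ good steps.
\end{itemize}

\textbf{Phase 1) Large gaps.} Initially, $\Delta$ contains a $(3\lambda+1,1)$-set. Filling and then stretching turns a $(3\lambda+1,\sigma)$-set into a $(4\lambda+1,\sigma)$-set and then into a $(3\lambda+1,2\sigma)$-set. This uses at most $12\lambda$ good steps. After $\lceil\log(4m^2)\rceil\le3\log m$ repetitions, the gap satisfies $\sigma\ge4m^2>n+L$. The phase uses at most $36\lambda\log m\le0.003m+36\log m$ good steps.

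\textbf{Phase 2) Many elements.} Fill repeatedly until the set has at least $L+1$ elements. After $i$ fillings, its size is $r_i=2\lambda+1+2^i\lambda\le4\cdot2^i\lambda$. A further filling takes place only if $r_i\le L$, which implies $2^i\lambda\le L$. Summing the geometric series, the phase uses at most $16L$ good steps. Discard the smallest element and keep $L$ of the others. This leaves a set $J\subseteq\Delta$ of $L$ integers larger than $n$, with gaps larger than $L$.

\textbf{Phase 3) Few repeated differences.} The $L^2$ pairs in $[0,L)\times J$ lie in $\Delta^2$. Their sums are distinct and larger than $n$. The pairs split into $2L-1$ diagonals, each of which is a chain. At a good step, at least $L^2-2L\lambda$ of them are therefore realized. After removing the at most $L$ sums already selected, at least $L^2/2$ sums remain on offer. Use $L$ good steps to select a set $\Gamma\subseteq\Delta$ as in Lemma \ref{lem:select}.

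The three phases use at most $0.003m+36\log m+17L<m/3$ good steps, so they end by step $H$. Extend the resulting point to $\overline Z$. At this point, $\Gamma\subseteq\Delta(E_H)$ and $\dim U\ge m-2\delta/m\ge L$. Let $X$ consist of $L$ elements of $\Delta(U)$.

By (\ref{eq:closed}), $X+\Gamma\subseteq\Delta(\T)$, and all elements of $X+\Gamma$ exceed $n$. On the other hand, $\Delta(\T)$ contains $[0,n]$ and has at most $D(m)=n+1+\delta$ elements. For large $m$, Lemma \ref{lem:select} now gives:
\[ \delta\ \ge\ |X+\Gamma|\ \ge\ \frac{L^2}{2\log L+8}\ \ge\ \frac{m^2}{2\cdot101^2\,\log m}\ >\ 10^{-5}\frac{m^2}{\log m}. \]
This contradicts the initial assumption on $\delta$. \qed

\paragraph{Proof of Theorem \ref{th:lower}.} Take $m\le C_K(n)$ from Proposition \ref{prop:nec}. Since $\delta=(m+2)^2-n-3\ge0$, we have $m\ge\sqrt n-2$. Proposition \ref{prop:slack} therefore applies for large $n$. The function $m^2/\log m$ is increasing, so:
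\[ (m+2)^2>n+10^{-5}\frac{m^2}{\log m}\ge n\Big(1+\frac{2\cdot10^{-5}-o(1)}{\log n}\Big). \]
Taking square roots gives $m\ge\sqrt n+(10^{-5}-o(1))\sqrt n/\log n$. None of the thresholds depends on $K$. \qed

\paragraph{Proof of Corollary \ref{cor:deg}.} Let $n$ be the largest integer with $C_K(n)\le m$, so that $C_K(n)\le m<C_K(n+1)$. Theorems \ref{th:upper} and \ref{th:lower} give $m=\sqrt n+\Theta(\sqrt n/\log n)$. Squaring gives $m^2-n=\Theta(n/\log n)=\Theta(m^2/\log m)$. \qed

\end{document}
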